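\documentclass{amsart}
\usepackage{amssymb}

\def\Q{{\mathbf Q}}
\def\Z{{\mathbf Z}}
\def\C{{\mathbf C}}
\def\T{{\mathbf T}}
\def\G{{\mathbf G}}
\def\K{{\mathbf K}}
\def\env{{\mathfrak G}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cO{{\mathcal O}}
\def\cS{{\mathcal S}}
\def\Gal{\mathrm{Gal}}
\def\End{\mathrm{End}}
\def\Tr{\mathrm{Tr}}
\def\vol{\mathrm{vol}}
\def\size{\mathrm{size}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\title[Images of $\ell$-adic representations and reductions]
{Images of $\ell$-adic representations and reductions of isogenous
abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\section{Introduction}

Suppose that $A$ is a principally polarized abelian variety of dimension
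$g\ge 2$ over a number field $F$, with Mumford-Tate group $GSp_{2g}$.
Suppose that $v$ is a place of residue characteristic $p$ at which $A$
has good, non-supersingular reduction, and that $\ell\ne p$ is a prime.
Each self-dual lattice $\Lambda\subset V_\ell(A)$ determines a
principally polarized abelian variety $A_\Lambda$ isogenous to $A$. The
Galois conjugates of $A_\Lambda$ correspond to the orbit of $\Lambda$
under the image of the $\ell$-adic representation.

In \S\ref{main} we determine how these conjugates are distributed modulo
$v$. Let $Z$ be a closed subset of the moduli space in characteristic
$p$ that does not contain the reductions of all the $A_\Lambda$. We
prove that the proportion of the conjugates of $A_\Lambda$ that reduce
into $Z$ tends to zero as $\Lambda$ varies (Theorem \ref{equi}). If $Z$
is irreducible and its monodromy is not the full symplectic group, the
proportion is at most a constant times a negative power of the degree of
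the isogeny (Theorem \ref{small}). At an ordinary place it follows that
the Galois orbits equidistribute to the Gauss point of the Berkovich
space (Corollary \ref{gauss}). The two theorems are proved more
generally for abelian varieties with real multiplication.

Silverberg and Zarhin \cite{SZ} proved unconditionally a consequence of
the Mumford-Tate Conjecture for the center of the algebraic envelope
$\env_\ell(F,A)$ of the $\ell$-adic image. The present results are also
unconditional, and they concern the whole image. They say that the
Zariski topology of the special fiber cannot tell the image from the
Mumford-Tate group. If the conjecture were known, a Galois orbit would
fill a fixed positive proportion of a fiber of a Hecke correspondence,
and the problem would be one in characteristic $p$ alone (see Conjecture
1.5 of \cite{LS}). Without it, the orbit might be a negligible part of
that fiber, and nothing is known in advance about its position relative
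to the endomorphisms of the reduction.

Theorem \ref{small} is strong enough to give cases of the conjecture
left open by Pink \cite{Pink}, including dimension four (Corollary
\ref{mt}). We do not prove the conjecture in general, but Theorems
\ref{small} and \ref{equi} hold in every dimension $g\ge2$, including
those where it remains open. We do not treat supersingular places, or
isogenies whose degrees involve varying primes.

The proof of Theorem \ref{small} uses an auxiliary prime $q$. All the
$A_\Lambda$ share a level $q^n$ structure. Frobenius forces their
reductions to lie on very few of the components above $Z$ at that level.
We construct a modular form of small weight and height that vanishes to
exponentially high order along these components, and we apply the
product formula.

Passing to \'etale covers in order to strengthen such a construction is
an idea of Ellenberg, Lawrence, and Venkatesh \cite{ELV} (see also
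\cite{BM}). The estimate of \S\ref{zero} follows the method of Edixhoven
and Yafaev \cite{EY} of intersecting a subvariety with its Hecke
translates. We depend throughout on the theorems of Faltings \cite{Fa},
and Corollary \ref{gauss} uses the density theorem of Chai \cite{Chai}.

See \cite{RY} for the distribution of such Galois orbits at an
archimedean place. See \cite{HMR} for the $p$-adic distribution of Hecke
orbits when $g=1$. See \cite{XY} for a use of the equidistribution of
points of small height in the study of Tate modules. The points
considered here have unbounded height.

\section{Definitions, notation, and lemmas}
\label{notation}

Let $E$ be a totally real number field and $\cO$ its ring of integers.
An {\em $\cO$-variety} is a principally polarized abelian variety with
an action of $\cO$ by endomorphisms fixed by the Rosati involution. If
$A$ is a complex $\cO$-variety, then $H=H_1(A,\Q)$ is a symplectic space
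over $E$, of dimension $2h$ say. The Hodge group $Hg(A)$ lies in the
group $R_{E/\Q}Sp(H)$, whose dimension is
$$m=[E:\Q]\,h(2h+1).$$

\begin{defn}
We call $A$ {\em generic} if the induced homomorphism
$Hg(A)_E\to Sp(H)$ is surjective.
\end{defn}

For $E=\Q$ this says that the Mumford-Tate group is $GSp_{2g}$. If $A$
is generic, then the $\cO$-linear endomorphisms of $A$ are the elements
of $\cO$.

Fix a generic $\cO$-variety $A$ of dimension $g\ge2$ over a number field
$F\subset\C$, and put $G_F=\Gal(\bar F/F)$. Fix a place $v$ of good
reduction, of residue characteristic $p$, and an extension $\bar v$ of
$v$ to $\bar F$. Let $O\subset F$ be the valuation ring of $v$, with
uniformizer $\varpi$ and residue field $k$, and let $A_v$ be the
reduction of $A$. Fix a prime $\ell\ne p$ and a prime $\lambda$ of $E$
with $E_\lambda=\Q_\ell$. The letters $C$ and $c$ denote positive
constants that depend only on the fixed data. Their values may change
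from line to line.

Let $T=T_\lambda(A)$ and $V=T\otimes\Q_\ell$. From now on $\Lambda$
denotes a self-dual lattice in $V$. Let $d(\Lambda,\Lambda')$ be the
least $j\ge0$ with $\ell^j\Lambda'\subseteq\Lambda$. This is a metric.
Put $r(\Lambda)=d(T,\Lambda)$. Let $A_\Lambda$ be the $\cO$-variety
obtained from $A$ by the quasi-isogeny that replaces $T$ by $\Lambda$ and
preserves the other Tate modules. Its stable Faltings height is at most
$C(1+r(\Lambda))$.

Choose $N\ge3$ prime to $p\ell$, and assume that the $N$-torsion of $A$
is rational over $F$. Let $\cA$ be the moduli scheme over $O$ of
principally polarized abelian varieties of dimension $g$ with symplectic
level $N$ structure. Let $\cS$ be the corresponding moduli scheme of
$\cO$-varieties. The endomorphisms $u$ with a given value of
$\Tr(uu^\dagger)$ form a finite scheme over $\cA$, so $\cS$ is finite
over $\cA$. Let $x_\Lambda\in\cS(\bar F)$ be the point given by
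$A_\Lambda$, and $\bar x_\Lambda\in\cS(\bar k)$ its reduction at
$\bar v$. Then $\sigma x_\Lambda=x_{\sigma\Lambda}$ for $\sigma\in G_F$.
The points $x_\Lambda$ are distinct, since $\pm1$ are the only elements
of $E$ that preserve the polarization.

\begin{defn}
For $Z\subseteq\cS_{\bar k}$, let $\mu_\Lambda(Z)$ be the proportion of
the lattices $\Lambda'$ in the $G_F$-orbit of $\Lambda$ such that
$\bar x_{\Lambda'}\in Z$.
\end{defn}

If $F'/F$ is finite, then $\mu_\Lambda$ is an average of the analogous
quantities over $F'$, for lattices with the same value of $r$. Thus we
may enlarge $F$ in proving our theorems. In particular, the assumption
on the $N$-torsion is harmless.

Let $\T_j$ be the finite \'etale correspondence on $\cS$ that replaces
the $\lambda$-adic Tate module by the self-dual lattices at distance $j$
from it. It is symmetric, and has degree at most $\ell^{Cj}$. Let $S$ be
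the component of $\cS_{\bar F}$ containing $x_T$. By strong
approximation $\T_jS=S$, and the orbit of any point under the $\T_j$ is
dense in $S(\C)$.

Let $\omega$ be a fixed, sufficiently divisible power of the Hodge line
bundle. It is ample on $\cA$ (Chapter V of \cite{FC}). We take it to be
very ample on $\cS$ and on the Baily-Borel compactification of $S$, and
we use it to measure degrees of subvarieties of $S$. Its two pullbacks
to a Hecke correspondence agree on the Baily-Borel compactification.

The {\em monodromy group} of an irreducible subvariety of $\cS_{\bar F}$
or $\cS_{\bar k}$ is the image of the fundamental group of its smooth
locus on a Tate module. We will use that a compact Zariski dense
subgroup of $Sp_{2h}(\Q_\ell)$ is open, its Lie algebra being a nonzero
ideal. For $Z\subseteq\cS_{\bar k}$, the dimension of the Zariski closure
of the $q$-adic monodromy group is the same for all primes $q\ne p$
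(Theorem 2.4 of \cite{LP95}; see also \cite{DA}).

\begin{defn}
An irreducible subvariety of $\cS_{\bar k}$ has {\em small monodromy} if
this dimension is less than $m$.
\end{defn}

This property passes from $Z$ to its irreducible subvarieties, since
each of them has a finite cover that maps to the normalization of $Z$.

\begin{lem}
\label{power}
Suppose $\gamma\in GL(V)$ is congruent to $1$ modulo $\ell^2$ on some
lattice, and $\|\cdot\|$ is the operator norm attached to an arbitrary
lattice. Then for every integer $e\ge1$,
$$\|\gamma\|\le(\ell^2e\,\|\gamma^e\|)^{4h^2}.$$
\end{lem}

\begin{proof}
If $Y\in\End(V)$ is integral over $\Z_\ell$, then $\Z_\ell[Y]$ is closed
and is spanned by $1,Y,\dots,Y^{2h-1}$. So its elements have norm at most
$\max(1,\|Y\|)^{2h}$. Let $X=\log\gamma$. The series for the logarithm
and exponential show that $eX\in\Z_\ell[(\gamma^e-1)/\ell]$ and
$\gamma\in\Z_\ell[X/\ell]$. Since $\|\gamma^e\|\ge1$, the inequality
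follows.
\end{proof}

\begin{lem}
\label{move}
There is a constant $C_0\ge1$ with the following property. Suppose
$G'\subseteq G_F$ is an open subgroup of index at most $D$, $R\ge1$, and
$r(\Lambda)\ge C_0(R+\log D)$. Then some $\sigma\in G'$ satisfies
$$R\le d(\Lambda,\sigma\Lambda)\le C_0R.$$
\end{lem}

\begin{proof}
Use the norm attached to $\Lambda$, so that
$\|\sigma\|=\ell^{d(\Lambda,\sigma\Lambda)}$. Let $G_0\subseteq G_F$ be
the subgroup acting trivially on $T/\ell^2T$. By \cite{Fa}, $G_0$ acts
semisimply on $V$ with commutant $\Q_\ell$. So its $\Z_\ell$-span has
finite index in $\End(T)$. Some element of $\End(T)$ has norm
$\ell^{2r(\Lambda)}$. Hence some $\sigma_0\in G_0$ has
$d(\Lambda,\sigma_0\Lambda)\ge2r(\Lambda)-C$.

Choose $1\le e\le D$ with $\sigma_1=\sigma_0^e\in G'$. If $C_0$ is large,
Lemma \ref{power} gives $d(\Lambda,\sigma_1\Lambda)\ge R$. Let $\sigma$
be the last of the elements $\sigma_1^{\ell^i}$ that moves $\Lambda$ by
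at least $R$. Lemma \ref{power} with $e=\ell$ gives
$d(\Lambda,\sigma\Lambda)\le4h^2(R+3)$.
\end{proof}

\begin{lem}
\label{self}
Suppose $W$ is an irreducible closed subvariety of $\cS_{\bar F}$ or of
$\cS_{\bar k}$ whose $\lambda$-adic monodromy group is open in
$Sp_{2h}(\Z_\ell)$. Let $J=\{j:W\subseteq\T_jW\}$. Then:
\begin{enumerate}
\item[{(i)}] if $J$ is infinite, then $\T_jW=W$ for all $j$;
\item[{(ii)}] if $W\subsetneq S$, then $J$ does not contain $s+1$ numbers
whose mutual differences are all at least $C\log(2\deg W)$.
\end{enumerate}
Here $s$ and $C$ are independent of $W$.
\end{lem}

\begin{proof}
Let $\G=Sp_{2h}(\Q_\ell)$ and $\K=Sp_{2h}(\Z_\ell)$, and let
$\K'\subset\K$ be the principal congruence subgroup of level $\ell^2$.
The group $\G$ acts on the pro-\'etale $\K$-torsor of symplectic bases of
the $\lambda$-adic Tate module. Let $\xi$ be a point of this torsor above
the generic point of $W$, and let $\Pi\subseteq\G$ be its stabilizer.
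Then $\Pi\cap\K$ is the monodromy group, so $\Pi$ is open. Moreover,
$j\in J$ exactly when $\Pi$ has an element of norm $\ell^j$. By a theorem
of Tits \cite{Prasad}, a proper open subgroup of $\G$ is compact. This
proves (i).

In (ii) we have $\Pi\ne\G$, because Hecke orbits are dense in $S$. So
$\Pi$ is compact. There are finitely many conjugacy classes of maximal
compact subgroups in $\G$. Hence for a constant $s$ and some $a\in\G$,
the group $\Pi'=\Pi\cap a\K'a^{-1}$ has index at most $s$ in $\Pi$. Let
$W'\subset S$ be the closure of the image of $\xi a$. Computing in two
ways the degree of the image of $\xi$ at level $\K\cap a\K a^{-1}$, we get
$$\deg W\cdot\vol(\Pi\cap\K)=\deg W'\cdot\vol(\Pi\cap a\K a^{-1})
\ge\vol(\Pi').$$
Since $\vol(\Pi\cap\K)\le s[\K:\K']\vol(\Pi'\cap\K')$, it follows that
$[\Pi':\Pi'\cap\K']\le C\deg W$. By Lemma \ref{power}, every element of
$\Pi'$ has norm at most $(2\deg W)^C$. Among any $s+1$ elements of $\Pi$,
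two lie in the same coset of $\Pi'$. Their norms differ by at most this
factor, which proves (ii).
\end{proof}

\section{Galois orbits in characteristic zero}
\label{zero}

\begin{lem}
\label{open}
Suppose $W\subseteq S$ is irreducible and closed, has positive dimension,
and contains some $x_\Lambda$. Then its $\lambda$-adic monodromy group is
open.
\end{lem}

\begin{proof}
Pass to a desingularization of $W$. Let $M\subseteq R_{E/\Q}Sp(H)$ be the
identity component of the Zariski closure of the Betti monodromy. If $M$
were trivial, the period map would be a bounded holomorphic map on a
finite cover, and so would be constant. Thus $M\ne1$, and $M_E\to Sp(H)$
is nontrivial. By the theorem of Deligne and Andr\'e (Theorem 1 of
\cite{Andre}), $M$ is normal in the generic Mumford-Tate group. That
group contains the parallel transport of $Hg(A_\Lambda)$. As $A$ is
generic, the image of $M_E$ is normal in $Sp(H)$, and hence is all of it.
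So the $\lambda$-adic monodromy group is Zariski dense.
\end{proof}

For $W\subseteq S$ irreducible and closed, let $\size(W)$ be $2\deg W$
times the number of conjugates of $W$ over $F$.

\begin{prop}
\label{estimate}
Suppose $W\subsetneq S$ is irreducible and closed, and $x_\Lambda\in W$.
Then $r(\Lambda)\le C\log\size(W)$.
\end{prop}

\begin{proof}
Let $D=\size(W)$, and let $G'$ be the stabilizer of $W$ in $G_F$. We use
induction on $\dim W$. If $W$ is a point, then $G'$ fixes $\Lambda$, and
Lemma \ref{move} with $R=1$ gives the result.

Suppose $\dim W>0$. Put $R_i=(2C_0)^iC'\log D$ for $0\le i\le s$, where
$C'$ is a large constant. We may assume that
$r(\Lambda)\ge C_0(R_s+\log D)$, since otherwise we are done. Lemma
\ref{move} gives $\sigma_i\in G'$ with
$j_i=d(\Lambda,\sigma_i\Lambda)\in[R_i,C_0R_i]$. The numbers $j_i$ differ
by at least $C'\log D$. By Lemmas \ref{open} and \ref{self}(ii),
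$W\not\subseteq\T_jW$ for some $j=j_i$.

Since $x_{\sigma_i\Lambda}\in W$, we have $x_\Lambda\in W\cap\T_jW$. By
B\'ezout's inequality, the degrees of the components of this intersection
add up to at most $\ell^{Cj}(\deg W)^2\le D^C$. These components are
permuted by $G'$. So a component through $x_\Lambda$ has size at most
$D^C$. Its dimension is less than $\dim W$, and the induction hypothesis
applies.
\end{proof}

\section{Auxiliary forms}
\label{forms}

Fix a prime $q\equiv1\pmod N$ different from $p$ and $\ell$. Let
$\cA_n\to\cA$ be the finite \'etale cover that classifies symplectic
similitudes $(\Z/q^n\Z)^{2g}\cong B[q^n]$ modulo scalars, where $B$ is the
universal abelian scheme. Let $\cS_n$ be its pullback to $\cS$. In this
section $\Tr$ denotes the trace of a finite \'etale cover.

A {\em form of weight $w$} on a scheme over $\cA$ is a section of
$\omega^w$. Since $g\ge2$, the forms on $\cA$ make up a finitely generated
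graded $O$-algebra, and forms on $\cA_n$ extend to the minimal
compactification (Chapter V of \cite{FC}).

\begin{lem}
\label{basis}
There is an integer $a$ with the following property. For each $n\ge1$,
there are a set $\cB_n$ of at most $e^{Cn}$ forms of weight $an$ on
$\cA_n$, and a set $\Theta_n$ of forms of weight $2an$ on $\cA_n$, such
that:
\begin{enumerate}
\item[{(i)}] neither $\cB_n$ nor $\Theta_n$ has a common zero;
\item[{(ii)}] for each $\theta\in\Theta_n$ there are forms $b^\theta$ of
weight $an$ on $\cA_n$ with
$$\theta f=\sum_{b\in\cB_n}b\,\Tr(b^\theta f)$$
for all functions $f$ on any base change of $\cA_n\to\cA$;
\item[{(iii)}] if $y\in\cA_n(\bar F)$ lies above $A_\Lambda$, the
projective point $(b(y))_{b\in\cB_n}$ has absolute logarithmic height at
most $Cn(n+r(\Lambda))$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cA'\to\cA$ classify the maximal isotropic subgroups of $B[q]$. Cover
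$\cA$ by finitely many affine open sets, each defined by the nonvanishing
of a form. Over each of them the algebra of $\cA'$ is projective, with a
perfect trace pairing. Choose dual generating families and clear
denominators. This gives finite sets of forms $b$ on $\cA'$ and $\theta$
on $\cA$ that satisfy (i) and (ii) for the cover $\cA'\to\cA$. As $\omega$
is sufficiently divisible, we may take $b$ and $b^\theta$ of weight $1$
and $\theta$ of weight $2$.

Let $e_1,\dots,e_{2g}$ be a basis of $\Z_q^{2g}$. Choose Lagrangian direct
summands $L_1,\dots,L_a$ so that each of the lines spanned by the $e_i$
and the $e_i+e_j$ is the intersection of two of them, modulo every power
of $q$. A similitude that preserves all the $L_i$ modulo $q^n$ is a
scalar. So a point $(B,\eta)$ of $\cA_n$ is determined by the subgroups
$\eta(L_i)\subset B[q^n]$.

Adjoin the subgroups $\eta(q^{n-j}L_i)$ one at a time, in order of
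increasing $j$. This factors the cover as
$$\cA_n=X_{an}\to\cdots\to X_1\to X_0=\cA.$$
At each step a known subgroup $P$ is enlarged to a subgroup $P'$, and
$P'/P$ is maximal isotropic in $(B/P)[q]$. Thus $X_i$ is open and closed
in the pullback of $\cA'$ along the map $\phi_i:X_{i-1}\to\cA$ given by
$B/P$. Since $q$ is a unit in $O$, the isogeny $B\to B/P$ identifies
$\phi_i^*\omega$ with $\omega$.

Pull back the forms $b$, $b^\theta$, and $\theta$ to $X_i$. Extending
functions by zero, we see that (ii) holds for $X_i\to X_{i-1}$. Now define
$\cB_n$, $\Theta_n$, and the forms $b^\theta$ by taking products with one
factor from each step. Then (i) is clear, and (ii) follows from the
transitivity of the trace.

The height in (iii) is the sum of $an$ heights, each computed from the
fixed forms $b$ at a point of $\cA'$. Each of these points lies above an
abelian variety of Faltings height at most $C(n+r(\Lambda))$. A fixed Weil
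height on $\cA'$ is bounded above by an affine linear function of the
Faltings height (\S3 of \cite{Fa}). This proves (iii).
\end{proof}

Recall that $\cS$ is normally flat along a subvariety with ideal $I$ if
all the sheaves $I^j/I^{j+1}$ are locally free on it. By generic flatness,
this holds along a dense open subset of any subvariety.

\begin{lem}
\label{cost}
Suppose $Z\subseteq\cS_k$ is a smooth, connected, locally closed
subvariety along which $\cS$ is normally flat. Suppose $Y$ is a connected
component of its preimage in $\cS_n$, of degree $\delta$ over $Z$, and
$t\ge1$. Let $I_Y$ be the ideal of $Y$ in a neighborhood of $Y$ in
$\cS_n$, so that $\varpi\in I_Y$. Then the submodule
$$P_Y=\Big\{(c_b)\in O^{\cB_n}:\ \sum c_bb\in I_Y^t\,\omega^{an}\Big\}$$
has colength at most $C\delta(nt)^C$. Here $C$ may depend on $Z$, but not
on $n$, $t$, or $Y$.
\end{lem}

\begin{proof}
Let $\mathcal R$ be the graded $O$-algebra of forms on $\cS$ generated by
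the forms from $\cA$ and by finitely many forms of weight $1$ that define
an immersion. Its part $\mathcal R_w$ of weight $w$ has at most $(w+1)^C$
generators. Let $\bar{\mathcal R}$ be its image in the ring of forms on
$Z$. This is a finitely generated graded domain over $k$, and its fraction
field contains every form on $Z$. Fix a nonzero homogeneous element
$\kappa$ of the conductor of its integral closure.

Choose $\theta\in\Theta_n$ not identically zero on $Y$. Let $1_Y$ be the
characteristic function of $Y$ on the preimage of $Z$. The form
$\Tr(b^\theta1_Y)$ on $Z$ is a sum of roots of the characteristic
polynomial of $b^\theta$. The coefficients of that polynomial are forms on
$\cA$, so this trace is integral over $\bar{\mathcal R}$. Hence
$\kappa\Tr(b^\theta1_Y)$ lifts to a homogeneous element
$u_b\in\mathcal R$. Put
$$\epsilon=\sum_{b\in\cB_n}u_bb.$$
This is a form of weight at most $Cn$ on $\cS_n$. By Lemma
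\ref{basis}(ii), it restricts to $\kappa\theta1_Y$ on the preimage of $Z$.

Let $Q$ be the local ring of $\cS$ at the generic point of $Z$, modulo the
$t$-th power of its maximal ideal. Trivialize $\omega$ over $Q$. The
algebra of $\cS_n$ over $Q$ is a product of local \'etale $Q$-algebras,
one for each component above $Z$. The factor $Q_Y$ is free of rank
$\delta$. The element $\epsilon^t$ is a unit in $Q_Y$ and is zero in the
other factors. Since $\theta$ is a unit in $Q_Y$, Lemma \ref{basis}(ii)
shows that $\cB_n$ spans $Q_Y$. So $\cB_n$ contains a basis
$b_1,\dots,b_\delta$ of $Q_Y$.

For $f=\sum c_bb$, the traces $\Tr(b_i\epsilon^tf)$ are polynomials in the
$u_b$ whose coefficients are forms on $\cA$. They therefore lie in
$\mathcal R_w$ for a fixed $w\le Cnt$. The conditions
$$\Tr(b_i\epsilon^tf)\in\varpi^t\mathcal R_w\qquad(1\le i\le\delta)$$
define a submodule of colength at most $\delta t(w+1)^C$. They imply that
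$f=0$ in $Q_Y$, because the trace pairing on $Q_Y$ is perfect. Thus $f$
lies in $I_Y^t\omega^{an}$ at the generic point of $Y$. The sheaves
$I_Y^j/I_Y^{j+1}$ are locally free, so the same holds all along $Y$.
\end{proof}

\section{Equidistribution}
\label{main}

We keep the notation of \S\ref{notation}.

\begin{thm}
\label{small}
Suppose $A$ is a generic $\cO$-variety, $A_v$ is not supersingular, and
$Z$ is an irreducible closed subvariety of $\cS_{\bar k}$ with small
monodromy. Then there are constants $C,c>0$ such that
$$\mu_\Lambda(Z)\le Ce^{-c\,r(\Lambda)}\quad\text{for all }\Lambda.$$
\end{thm}

\begin{proof}
By induction on the dimension, we may replace $Z$ by a dense open subset.
Enlarging $F$, we may then assume that $Z$ is defined over $k$ and
satisfies the hypotheses of Lemma \ref{cost}. Constants may now depend on
$Z$.

{\em Step 1: Frobenius.}
Fix $z\in Z(\bar k)$, with $q$-adic Tate module $T_z$. Let $\Gamma$ be the
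image of the arithmetic fundamental group of $Z$ on $T_z$, and let
$\mathfrak h$ be its Lie algebra. Write $\mathfrak{sp}$ for the Lie
algebra of $E$-linear skew endomorphisms of a rational $q$-adic Tate
module. It is perfect, of dimension $m$. The algebra
$[\mathfrak h,\mathfrak h]$ lies in the Lie algebra of the geometric
monodromy group, so $\mathfrak h$ does not contain $\mathfrak{sp}$.

Let $X\in\End(V_q(A))$ be the logarithm of a suitable positive power of
the Frobenius endomorphism of $A_v$. For each prime $\mathfrak q$ of $E$
above $q$, the map
$$\End^0_E(A_v)\otimes_EE_{\mathfrak q}\to\End(V_{\mathfrak q}(A))$$
is injective. If $X$ acted on $V_{\mathfrak q}(A)$ by an element of
$E_{\mathfrak q}$, then a power of Frobenius would lie in the totally real
field $E$, and $A_v$ would be supersingular. So $X$ centralizes no simple
factor of $\mathfrak{sp}$.

Let $\Xi$ be the set of $\cO$-linear isomorphisms $\beta:T_q(A)\to T_z$
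that respect the Weil pairings up to $\Z_q^\times$ and satisfy
$$\beta X\beta^{-1}\in\mathfrak h.$$
This is a Zariski closed condition on a torsor under a connected group of
dimension $m+1$. It does not hold identically, because the span of the
conjugates of $X$ contains $\mathfrak{sp}$. An analytic subset of
$\Z_q^{4g^2}$ of dimension at most $m$ has $O(q^{mn})$ residues modulo
$q^n$ (Th\'eor\`eme 8 of \cite{Serre}). The set $\Xi$ is stable under
$\Gamma$ and under scalars. Hence $\Xi$ has at most $Cq^{(m-1)n}$ classes
modulo $q^n$ and scalars.

{\em Step 2: the components that are met.}
Fix a symplectic basis $\eta:\Z_q^{2g}\to T_q(A)$. Since
$T_q(A_\Lambda)=T_q(A)$, it lifts $x_\Lambda$ to a point
$y\in\cS_n(\bar F)$. Let $F_n=F(A[q^n])$. Let $L\supseteq F_n$ be a finite
Galois extension of $F$, contained in $F(A[q^n\ell^\infty])$, over which
$y$ is rational. Then $L/F$ is unramified at $v$.

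For each place $w$ of $F_n$ above $v$, choose $\sigma_w\in G_F$ that pulls
$\bar v$ back to $w$. The set $\Xi\sigma_w\eta$ gives a $\Gamma$-stable
subset of the fiber of $\cS_n$ at $z$. It therefore corresponds to a union
$Z_w$ of components of the preimage of $Z$, and
\begin{equation}
\label{few}
\deg(Z_w/Z)\le Cq^{(m-1)n}.
\end{equation}

We claim that if $u$ is a place of $L$ above $w$ at which $x_\Lambda$
reduces into $Z$, then $y$ reduces into $Z_w$ at $u$. Choose
$\sigma\in G_F$ that agrees with $\sigma_w$ on $F_n$ and pulls $\bar v$
back to $u$. The point $\sigma y$ is $x_{\sigma\Lambda}$ with the level
structure $\sigma\eta$. Specialization, followed by an \'etale path in $Z$
from $\bar x_{\sigma\Lambda}$ to $z$, gives an isomorphism
$$\beta:T_q(A)=T_q(A_{\sigma\Lambda})\to T_z.$$
The quasi-isogeny between the reductions of $A$ and $A_{\sigma\Lambda}$ is
defined over a finite field. So $\beta$ carries a power of Frobenius into
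$\Gamma$. Thus $\beta\in\Xi$, and the claim follows.

{\em Step 3: the form.}
Let $S_n$ be the component of $\cS_{n,\bar F}$ containing $y$. By strong
approximation, its degree over $S$ is at least $cq^{mn}$. By Lemma
\ref{basis}, the set $\cB_n$ spans the generic fiber of $\omega^{an}$ on
$S_n$ over the function field of $S$. So some subset
$\cB'\subseteq\cB_n$, with $\nu\ge cq^{mn}$ elements, is linearly
independent over $\bar F$ on $S_n$.

Consider the vectors $(c_b)_{b\in\cB'}$ of algebraic integers of $F_n$
that lie in the extension of $P_Y$ to the valuation ring of $w$, for every
$w$ above $v$ and every component $Y$ of $Z_w$. By Lemma \ref{cost} and
\eqref{few}, they form a sublattice whose index $I$ satisfies
$$\frac{\log I}{\nu[F_n:\Q]}\le Cq^{-n}(nt)^C.$$
Take $t=\lceil q^{c_1n}\rceil$, with $c_1>0$ so small that the right side
is bounded.

The fields $F_n$ ramify only at a fixed finite set of primes, and
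$\log[F_n:\Q]\le Cn$. By Hensel's bound (\S1 of \cite{Serre}), their root
discriminants are at most $e^{Cn}$. Minkowski's theorem now gives a
nonzero vector in our sublattice whose entries have absolute value at most
$e^{Cn}$ at every archimedean place. Put $f=\sum c_bb$. This form is not
identically zero on $S_n$.

{\em Step 4: nonvanishing.}
Suppose $f(y)=0$. A component of the divisor of $f$ through $y$ maps onto
an irreducible divisor $W\subset S$ containing $x_\Lambda$. The form $f$
has weight $an$ and is defined over $F_n$, and both $[F_n:F]$ and the
degree of $\cS_n\to\cS$ are at most $e^{Cn}$. So $\size(W)\le e^{Cn}$. By
Proposition \ref{estimate}, $r(\Lambda)\le C_1n$, with $C_1$ independent
of $\Lambda$ and $n$.

We may assume $r(\Lambda)\ge2C_1$. We now take
$n=\lfloor r(\Lambda)/(2C_1)\rfloor$, so that $f(y)\ne0$.

{\em Step 5: the product formula.}
For each place $u$ of $L$, let $|\cdot|_u$ extend the usual absolute value
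on $\Q$, and put $n_u=[L_u:\Q_u]/[L:\Q]$. The product formula and Lemma
\ref{basis}(iii) give
$$\sum_un_u\log\frac{|f(y)|_u}{\max_{b\in\cB_n}|b(y)|_u}
\ge-Cn(n+r(\Lambda)).$$
The archimedean places contribute at most $Cn$. Each finite place
contributes at most $0$.

Suppose $u$ lies above $v$ and $x_\Lambda$ reduces into $Z$ at $u$. Then
$y$ is integral at $u$. By Step 2 it reduces into a component $Y$ of
$Z_w$, where $w$ is the place below $u$. As $\varpi$ is a uniformizer at
$u$, the point $y$ pulls $I_Y$ back to $(\varpi)$. The forms in $\cB_n$
generate $\omega^{an}$, so the quotient inside the logarithm is at most
$|\varpi|_u^t$. The total weight of these places is
$\mu_\Lambda(Z)[F_v:\Q_p]/[F:\Q]$. Therefore
$$t\,\mu_\Lambda(Z)\le Cn(n+r(\Lambda))\le Cr(\Lambda)^2.$$
Since $t\ge q^{c_1n}$, the theorem follows.
\end{proof}

\begin{thm}
\label{equi}
Suppose $A$ is a generic $\cO$-variety and $A_v$ is not supersingular.
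Suppose $Z$ is a closed subset of $\cS_{\bar k}$ that does not contain all
the points $\bar x_\Lambda$. Then $\mu_\Lambda(Z)\to0$ as
$r(\Lambda)\to\infty$. In particular, the reduction of any infinite
$G_F$-stable set of points $x_\Lambda$ has the same Zariski closure as the
reduction of the set of all of them.
\end{thm}

\begin{proof}
Suppose that $\limsup\mu_\Lambda(Z)>0$. Replace $Z$ by a closed subset
that is minimal with this property. Then $Z$ is irreducible. By Theorem
\ref{small} its monodromy is not small. So its $\lambda$-adic monodromy
group is Zariski dense in $Sp_{2h}$, and hence open.

Choose $\varepsilon>0$ such that $\mu_\Lambda(Z)\ge\varepsilon$ for
infinitely many $\Lambda$, and an integer $e\ge2/\varepsilon$. Let
$R\ge1$. For each such $\Lambda$ with $r(\Lambda)$ large, apply Lemma
\ref{move} with the numbers $(2C_0)^iR$, for $1\le i\le e$. By the
triangle inequality we obtain $\sigma_1,\dots,\sigma_e\in G_F$ with
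$$R\le d(\sigma_i\Lambda,\sigma_{i'}\Lambda)\le R'\qquad(i\ne i'),$$
where $R'$ is independent of $\Lambda$.

The sets $\{\tau\in G_F:\bar x_{\tau\sigma_i\Lambda}\in Z\}$ each have
Haar measure at least $\varepsilon$. So two of them, say those for $i$ and
$i'$, meet in measure at least $e^{-2}$. With
$j=d(\sigma_i\Lambda,\sigma_{i'}\Lambda)$, this gives
$$\mu_\Lambda(Z\cap\T_jZ)\ge e^{-2}.$$
Some $j\in[R,R']$ occurs for infinitely many $\Lambda$. By minimality,
$Z\subseteq\T_jZ$ for this $j$. As $R$ was arbitrary, Lemma \ref{self}(i)
shows that $Z$ is stable under all the $\T_j$. Since $Z$ contains one of
the points $\bar x_\Lambda$, it contains them all, a contradiction.
\end{proof}

\begin{cor}
\label{gauss}
Suppose $E=\Q$, the Mumford-Tate group of $A$ is $GSp_{2g}$, and $A_v$ is
ordinary. Then, as $r(\Lambda)\to\infty$:
\begin{enumerate}
\item[{(i)}] $\mu_\Lambda(Z)\to0$ for every proper closed subset $Z$ of
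$\cA_{\bar k}$;
\item[{(ii)}] on the Berkovich space of the minimal compactification of
$\cA$ over $\C_p$, the uniform measures on the Galois orbits of the
$x_\Lambda$ converge weakly to the Dirac measure at the Gauss point.
\end{enumerate}
\end{cor}

\begin{proof}
By Theorem 2 of \cite{Chai}, the $\ell$-power Hecke orbit of an ordinary
point is Zariski dense in the moduli space. Up to level structure, the
orbit of $A_v$ lies in the union of the set of the $\bar x_\Lambda$ and
its image under one finite correspondence. Since $\cA_{\bar k}$ is
irreducible, the points $\bar x_\Lambda$ are dense in it. So (i) follows
from Theorem \ref{equi}.

The preimage of a proper closed subset of the special fiber under the
reduction map is open. By (i), it has mass zero for every limit measure.
There are only countably many such subsets. The complement of the union of
their preimages is the Gauss point, which is the unique point reducing to
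the generic point. This proves (ii).
\end{proof}

Allowing $E\ne\Q$ in Theorem \ref{small} lets us recover information about
the image itself.

\begin{cor}
\label{mt}
Suppose $A_0$ is an abelian variety of dimension $h\ge2$ over a number
field $F$, with Mumford-Tate group $GSp_{2h}$. Suppose $2h$ is neither
$\binom{2j}{j}$ with $j\ge3$ odd, nor $2^j$ with $j\ge5$ and
$j\equiv1,2\pmod4$. Then $\env_\ell(F,A_0)=GSp_{2h}$ for every prime
$\ell$.
\end{cor}

\begin{proof}
Enlarge $F$ so that the groups $\env_\ell=\env_\ell(F,A_0)$ are connected.
By Serre's theory of Frobenius tori (see \S3 of \cite{Pink} and
\cite{LP97}), there is a place $v$ of good reduction whose Frobenius $\pi$
generates a Zariski dense subgroup of a maximal torus of $\env_\ell$, for
every $\ell\ne p$. Since $\env_\ell$ is absolutely irreducible \cite{Fa},
the reduction is not supersingular. So the splitting field $M$ of $\pi$ is
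a CM field. Choose $\ell\ne p$ and an embedding $M\subset\Q_\ell$. Then
$\env_\ell$ is split. Let $E$ be the maximal totally real subfield of $M$,
and let $\lambda$ be the prime given by the embedding.

We claim that the derived group of $\env_\ell$ is almost simple. Suppose
instead that it is an almost direct product $G_1G_2$ of nontrivial
connected groups. Let $e_\alpha\in M\otimes\Q[\pi]$ be the projector onto
the eigenvalue $\alpha$. A nontrivial cocharacter of $G_2$ with values in
the Frobenius torus has derivative $\sum n_\alpha e_\alpha$, where
$n_\alpha\in\Z$ and $n_{\bar\alpha}=-n_\alpha$. Complex conjugation and
the Rosati involution each interchange $e_\alpha$ and $e_{\bar\alpha}$.
Multiplying by a purely imaginary element of $M$, we obtain
$$0\ne u\in E\otimes\Q[\pi],\qquad u^\dagger=-u,$$
whose $\lambda$-adic realization commutes with $G_1$.

Choose an $\cO$-lattice in $H_1(A_0,\Q)\otimes E$ that is self-dual for
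the trace of the polarization form. It defines a generic $\cO$-variety
$A$, isogenous to a power of $A_0$. After enlarging $F$, we have
$V_\lambda(A)=V_\ell(A_0)$. We may scale $u$ so that it is an endomorphism
of $A_v$. The lattices $\Lambda=\gamma T$ with $\gamma\in G_1(\Q_\ell)$
form an infinite $G_F$-stable set, and $u$ preserves each of them.

Let $Z\subseteq\cS_{\bar k}$ be the closed locus of $\cO$-varieties that
have a skew $\cO$-linear endomorphism with the same value of
$\Tr(uu^\dagger)$ as $u$. Then $\mu_\Lambda(Z)=1$ for all the lattices
just described. On each irreducible component of $Z$, an open subgroup of
the monodromy group commutes with a nonzero skew $\cO$-linear
endomorphism. So each component has small monodromy. This contradicts
Theorem \ref{small}, and proves the claim.

By Corollary 5.11 of \cite{Pink}, the derived group is of classical type
and $V_\ell(A_0)$ is minuscule. The symplectic representations of this
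kind of an almost simple group are the standard representation of
$Sp_{2h}$, the representation $\bigwedge^j$ of $SL_{2j}$ for $j$ odd, the
spin representation of type $B_j$ for $j\equiv1,2\pmod4$, and the
half-spin representations of type $D_j$ for $j\equiv2\pmod4$. Our
hypothesis leaves only the first. Hence $\env_\ell=GSp_{2h}$. Finally, the
Mumford-Tate Conjecture for one prime implies it for all primes (Theorem
4.3 of \cite{LP95}).
\end{proof}

\end{document}
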